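# Q-polynomial distance-regular graphs of large diameter are known or have classical parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Q-polynomial distance-regular graph of diameter at least 180 has classical parameters, or is a polygon, an Odd graph, a folded cube, a folded Johnson graph or a folded halved cube. In particular, the q-Racah type does not occur in large diameter and valency at least three, and the conjecture of Bannai and Ito that $q$ is real holds. We also prove a conjecture of Koolen, Ge, Lv and Yang on the classical parameter $\alpha$ when $b\ge2$.

## 1. Introduction

Let $\Gamma$ be a distance-regular graph with diameter $D\ge3$, valency $k$ and intersection numbers $a_i,b_i,c_i$. It has *classical parameters* $(D,b,\alpha,\sigma)$ if

$$c_i=[i](1+\alpha[i-1]),\qquad b_i=([D]-[i])(\sigma-\alpha[i])\qquad(0\le i\le D),$$

where $[i]=1+b+\dots+b^{i-1}$. In that case $b$ is an integer other than $0,-1$ [2, Proposition 6.2.1].

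If $\Gamma$ is Q-polynomial, its dual eigenvalues $\theta_0^*,\dots,\theta_D^*$ are distinct and satisfy a recurrence

$$\theta^*_{i-1}-\beta\theta_i^*+\theta^*_{i+1}=\gamma^*. \tag{1}$$

Write $\beta=q+q^{-1}$ with $q\in\mathbb C$.

### Previous results

Bannai's problem asks for all Q-polynomial distance-regular graphs of large diameter [1, 5]. The case $q=\pm1$ is solved; see (K3) below. For $q\ne\pm1$, every known family of unbounded diameter, apart from the polygons, has classical parameters. Whether this is forced has remained open; see Leonard [9]. Bannai and Ito conjectured the weaker statement that $q$ is real for large $D$ (polygons excepted), and Caughman [3] proved this for bipartite graphs.

To my knowledge, all previous results on this question need an additional hypothesis. The main cases settled are:

- bipartite graphs, for $D\ge12$ by Caughman [4] and for $D\ge9$ by Miklavič [11];
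- almost-bipartite graphs with $D\ge4$, by Lang and Terwilliger [8];
- graphs with two Q-polynomial structures and $D\ge5$, by Dickie [6].

For classical parameters with $b\ge2$, Koolen, Ge, Lv and Yang [7] proved $\alpha<b^2(b+1)+1$ when $D\ge9$. They conjectured that for large $D$ one has $\alpha\le b+\sqrt b$, and $\alpha\le b$ unless $b$ is a square [7, Conjecture 1.4]. They verified this for $b\le100$ and $D\geq 14$.

### New results

**Theorem 1.** *Let $\Gamma$ be a Q-polynomial distance-regular graph with $k\ge3$, $D\ge180$ and $q\neq\pm1$. After replacing $q$ by $q^{-1}$ if necessary, $q$ is an integer, $\theta_i^*$ is an affine function of $q^{-i}$, and $\Gamma$ has classical parameters $(D,q,\alpha,\sigma)$.*

In the notation of Bannai and Ito, this says that $s^*=0$. Combining it with (K3) gives:

**Corollary.** *A Q-polynomial distance-regular graph with $D\ge180$ has classical parameters with $|b|\ge2$, or it is a polygon, a Hamming, Doob, Johnson or Odd graph, a halved cube, a folded cube, a folded Johnson graph or a folded halved cube.*

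**Theorem 2.** *There is an absolute constant $D_1$ with the following property. If $\Gamma$ has classical parameters $(D,b,\alpha,\sigma)$ with $b\ge2$ and $D\ge D_1$, then either*

$$\alpha\in\Big\{0,\ b-1,\ \frac{b^2}{b+1},\ b\Big\},$$

*or there is an integer $t\geq2$ such that*

$$b=t^2,\qquad \alpha=t^2+t,\qquad \sigma=t\,\frac{t^{2D\pm1}-1}{t-1}.$$

The last formulas are those of the half dual polar graphs. Theorem 2 proves the conjecture of [7] for all $b\ge2$, with a threshold independent of $b$.

The constant 180 is not optimized, and I have not computed $D_1$. I know no example of large diameter with $\alpha=b^2/(b+1)$, but I cannot exclude this value. The classification of the graphs with given classical parameters remains open.

### Method

Miklavič and Terwilliger [12] view a bipartite graph as a ranked poset and turn the tridiagonal relation into a linear dependency among products of lowering and raising matrices on each rank. A similar dependency holds without assuming bipartiteness.

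The dependency expresses $c_i$ as a rational function of $q^i$, and counting chains in the poset gives divisibilities among the $c_i$. Each of these facts is known. The new step is to play them against each other using heights. The divisibilities bound the height of the rational function from above, whereas a nonzero finite pole would force that height to be large.

## 2. Quoted results

We use standard facts from [2], including $1=c_1\le c_2\le\dots\le c_D$, and the following results.

**(K1)** [14, Lemma 5.4] Let $\Gamma$ be Q-polynomial with adjacency matrix $A$, and fix a vertex $x$. Let $A^*$ be diagonal with $A^*_{yy}=\theta^*_{\partial(x,y)}$. Then (1) holds, and there are scalars $\gamma,\varrho$ with

$$[A,\ A^2A^*-\beta AA^*A+A^*A^2-\gamma(AA^*+A^*A)-\varrho A^*]=0.$$

**(K2)** [1, §III.7] If $\Gamma$ is Q-polynomial with $k\ge3$ and $D\ge34$, its eigenvalues are integers.

**(K3)** A Q-polynomial distance-regular graph with $k\geq3$, $q=\pm1$ and $D\ge14$ is one of the named graphs in the Corollary. This combines work of Egawa, Neumaier, Terwilliger, Metsch and others; see [5, §5]. It is used only for the Corollary.

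**(K4)** [2, Theorem 8.4.3] For classical parameters with $b\ge 2$ and $D\geq4$, put $\omega_j=1+\alpha[j]+b^j\sigma$. Two of the eigenvalue multiplicities are

$$m_1=\frac{b[D]\sigma\,\omega_{D-2}}{(\sigma-\alpha+b)(1+\alpha[D-1])},$$

$$m_2=\frac{b^2[D][D-1]\,\sigma(\sigma-\alpha)\,\omega_{D-1}\omega_{D-4}}{[2](\sigma-\alpha+b)(\sigma-\alpha[2]+b^2)(1+\alpha[D-1])(1+\alpha[D-2])}.$$

**(K5)** (Lv and Koolen [10, Theorem 1]) For classical parameters with $b\ge2$ and $D\ge3$, either $\Gamma$ is a Grassmann graph ($\alpha=b$), or it is a bilinear forms graph ($\alpha=b-1$), or

$$\sigma<\tfrac{2(b+2)}{2b+3}\,[D]\,\max\{(b+2)(\alpha b+b+\alpha),\ (b+1)(b^2+b+2)-3\}.$$

The last two results are used only for Theorem 2.

## 3. The poset and its dependency

Fix a vertex $x$. As in [12], put $y\le z$ if $\partial(x,y)+\partial(y,z)=\partial(x,z)$. The rank of $y$ is $\partial(x,y)$. Write $A=L+F+R$, where $L$, $F$, $R$ respectively lower, preserve and raise the rank.

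**Lemma 3.** *If $i+n\le D$, then $c_1\cdots c_n$ divides $c_{i+1}\cdots c_{i+n}$.*

*Proof.* A nonzero entry of $L^n$ counts the maximal chains of an interval of length $n$. These are the geodesics between its endpoints, so the entry equals $c_1\cdots c_n$. A column of $L^n$ indexed by a vertex of rank $i+n$ has sum $c_{i+1}\cdots c_{i+n}$. ∎

Now let $\Gamma$ be Q-polynomial with respect to the eigenvalue $\theta$. Extend $\theta_i^*$ to all $i\in\mathbb Z$ by (1), and put $\delta_i=\theta^*_{i-1}-\theta^*_i$. Then $\delta_{i-1}+\delta_{i+1}=\beta\delta_i$. The standard relation $c_i\theta^*_{i-1}+a_i\theta_i^*+b_i\theta^*_{i+1}=\theta\theta^*_i$ becomes

$$c_i\delta_i-b_i\delta_{i+1}=(\theta-k)\theta_i^*\qquad(0\le i\le D). \tag{2}$$

The next lemma is known (compare [13, 14]). We derive it by the method of [12].

**Lemma 4.** *There is a polynomial $\varphi$ of degree at most 2 such that $a_i\delta_i\delta_{i+1}=\varphi(\theta_i^*)$ for $0\le i\le D$.*

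*Proof.* Expanding (K1) gives

$$A^3A^*-A^*A^3-(\beta+1)(A^2A^*A-AA^*A^2)=\gamma(A^2A^*-A^*A^2)+\varrho(AA^*-A^*A).$$

Substitute $A=L+F+R$ and take the component from rank $i$ to rank $i-2$, where $2\le i\le D$. On vectors supported in rank $i$ we obtain

$$\delta_{i-2}FL^2-(\delta_{i-1}+\delta_i)LFL+\delta_{i+1}L^2F=\gamma(\theta_i^*-\theta^*_{i-2})L^2 .$$

Take a column sum and divide by $c_ic_{i-1}$:

$$\delta_{i-2}a_{i-2}-(\delta_{i-1}+\delta_i)a_{i-1}+\delta_{i+1}a_i=\gamma(\theta_i^*-\theta^*_{i-2}).$$

This says that

$$\omega=\delta_{i+1}a_i-\delta_{i-1}a_{i-1}-\gamma(\theta_i^*+\theta^*_{i-1})$$

is independent of $i$ for $1\le i\le D$. Multiplying by $\delta_i$ shows that $a_i\delta_i\delta_{i+1}+\gamma\theta_i^{*2}+\omega\theta_i^*$ is independent of $i$ for $0\le i\le D$. ∎

## 4. An arithmetic proposition

**Proposition 5.** *Let $K$ be a number field and $q,y_0\in K^\times$, and put $y_i=y_0q^i$. Assume that $q$ is not a root of unity, that $q+q^{-1}\in\mathbb Q$, and that $y_i^2+y_i^{-2}\in\mathbb Q$ for $0\le i\le D$. Let*

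$$U(y)=(y^2-1)(\rho y^2-1),\qquad \rho\in\{q,q^{-1}\},$$

*and let $P\in K[y]$ have degree at most 4. Assume $P(1)\ne0$, $U(y_1)\ne0$ and*

$$P(y_i)=c_iU(y_i)\qquad(0\le i\le D),$$

*where $c_0=0$ and $1=c_1\le\dots\le c_D$ are integers satisfying the conclusion of Lemma 3. Then $D<180$.*

### Notation for heights

For each place $v$ of $K$, let $|\cdot|=|\cdot|_v$ extend the usual real or $p$-adic absolute value. Every sum over places carries the weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$, so the infinite places have total weight 1.

For $z\in K^\times$, the product formula is $\sum_v\log|z|=0$, and the height is $h(z)=\sum_v\log\max(1,|z|)$. We have $h(z^n)=|n|h(z)$ and $h(zw)\le h(z)+h(w)$.

Put $\eta=h(q)$. Then

$$\log2\le2\eta. \tag{3}$$

This is clear if $q$ is rational. Otherwise $q$ has minimal polynomial $wx^2-ux+w$ over $\mathbb Z$ with $w>0$, and $2\eta=\log w+\big|\log|q|\big|$ in any complex embedding. Either $w\ge2$, or $w=1$ and $|u|\ge3$. Both cases give (3).

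Let $\epsilon=\epsilon_v$ be 2 at infinite places and 1 at finite places. At each place define

$$\langle z\rangle=\max(|z|,|z|^{-1}),\qquad d(z)=\frac{|z-1|}{\max(1,|z|)},\qquad \Delta_m=\prod_{j=1}^m d(q^j).$$

Then $d(z)=d(1/z)\le\epsilon$. For $z\ne0,1$, the product formula gives

$$\sum_v\log\langle z\rangle=2h(z),\qquad -\sum_v\log d(z)=h(z),\qquad -\sum_v\log\Delta_m=\tbinom{m+1}2\eta. \tag{4}$$

Since $d(z)\le\epsilon$, it follows that

$$-\sum_{v\text{ finite}}\log d(z)\le h(z)+\log2,\qquad -\sum_{v\text{ infinite}}\log d(z)\le h(z). \tag{5}$$

We need two local inequalities. The first is

$$d(z/w)=\frac{|z-w|}{\max(|z|,|w|)}\le\epsilon\max(d(z),d(w)). \tag{6}$$

To see this, invert both $z$ and $w$ if necessary so that $\max(|z|,|w|)\ge1$, and apply the triangle inequality. The second is

$$\frac{\Delta_m}{\Delta_j\Delta_{m-j}}\le\begin{cases}1&v\text{ finite},\\ \binom mj&v\text{ infinite}.\end{cases} \tag{7}$$

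Here we may assume $|q|\le1$. The left side is then the absolute value of a Gaussian binomial coefficient, which is a polynomial in $q$ whose nonnegative integer coefficients sum to $\binom mj$.

For a polynomial $W$, let $\|W\|$ be the maximum of the absolute values of its coefficients if $v$ is finite, and their sum if $v$ is infinite. This norm is submultiplicative, and it is multiplicative at finite places by Gauss's lemma.

### Proof of Proposition 5

We may assume $D\ge45$. Put $\mu=\max_{0\le i\le D}h(y_i)$.

**Step 1: $\log c_4\le6\mu+389\eta$.**

Put $N=c_1\cdots c_9$, $\tilde P(x)=P(y_1x)$ and $\tilde U(x)=U(y_1x)$. Thus $\tilde P(q^i)=c_{i+1}\tilde U(q^i)$. We claim that at every finite place

$$|N|\ge\left(\frac{|\tilde U(1)|}{\|\tilde U\|}\right)^9\langle q\rangle^{-774}\Delta_{36}. \tag{8}$$

Replacing $q,\tilde P,\tilde U$ by $q^{-1},x^4\tilde P(1/x),x^4\tilde U(1/x)$ preserves both the relation and (8). So we may assume $|q|\le1$.

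The polynomial $W(x)=\prod_{j=0}^8\tilde P(q^jx)$ has degree at most 36. For $0\le i\le36$, the divisibility hypothesis gives

$$|W(q^i)|\le|c_{i+1}\cdots c_{i+9}|\,\|\tilde U\|^9\le|N|\,\|\tilde U\|^9.$$

Apply Lagrange interpolation at $1,q,\dots,q^{36}$. The numerators $\prod_{l\neq i}(x-q^l)$ have norm 1. By (7), the denominators satisfy

$$\prod_{l\ne i}|q^i-q^l|=|q|^{\sum_{l\ne i}\min(i,l)}\Delta_i\Delta_{36-i}\ge|q|^{630}\Delta_{36}.$$

Hence $\|W\|\le|N|\,\|\tilde U\|^9|q|^{-630}/\Delta_{36}$.

On the other hand, $\|\tilde P(q^jx)\|\ge|q|^{4j}\|\tilde P\|$. Also $\|\tilde P\|\ge|\tilde P(1)|=|\tilde U(1)|$, because $c_1=1$. Therefore $\|W\|\ge|q|^{144}|\tilde U(1)|^9$, and (8) follows.

Now $|\tilde U(1)|/\|\tilde U\|=d(y_1^2)\,d(\rho y_1^2)$. Take $-\log$ of (8) and sum over the finite places. By (3)–(5),

$$\log N\le9(4\mu+\eta+2\log2)+1548\eta+666\eta+36\log2\le36\mu+2331\eta.$$

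Since $N\ge c_4^6$, Step 1 follows.

**Step 2: the quantity $\mathcal H=\sum_v\log\max(\|P\|,\|U\|)$ satisfies $\mathcal H\le14\mu+432\eta$.**

Since $c_0=0$, interpolation at $y_0,\dots,y_4$ gives

$$P(y)=\sum_{i=1}^4c_iU(y_i)\prod_{\substack{0\le l\le4\\ l\ne i}}\frac{y-y_l}{y_i-y_l}.$$

At any place we have

$$|U(y_i)|\le\|U\|\max(1,|y_i|)^4,\qquad \|y-y_l\|\le\epsilon\max(1,|y_l|),$$

and $|y_i-y_l|=\max(|y_i|,|y_l|)\,d(q^{i-l})$. Moreover,

$$\frac{\max(1,|y_i|)\max(1,|y_l|)}{\max(|y_i|,|y_l|)}\le\min(\langle y_i\rangle,\langle y_l\rangle).$$

Bound this minimum by $\langle y_i\rangle$ when $l=0$, and by $\langle y_l\rangle$ otherwise. The product over $l\ne i$ is then at most $\prod_{l=1}^4\langle y_l\rangle\le\langle y_1\rangle^4\langle q\rangle^6$. Using (7) and $\sum_i\binom4i\le2^4$, we get

$$\|P\|\le\max(1,|c_4|)\,\|U\|\,\epsilon^8\langle y_1\rangle^4\langle q\rangle^6/\Delta_4.$$

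The right side also bounds $\|U\|$, because $\Delta_4\le\epsilon^4$. Finally, $\|U\|\le\epsilon^2\max(1,|\rho|)$. Summing logarithms over all places gives

$$\mathcal H\le\log c_4+8\mu+23\eta+10\log2\le14\mu+432\eta.$$

**Step 3: no $y_i$ with $0\le i\le D$ equals 1, and**

$$\Lambda:=\sum_v\max_{0\le i\le D}\big(-\log d(y_i)\big)\le\mathcal H+2\mu+\log2. \tag{9}$$

Write $P-c_iU=(y-y_i)S_i$ with $S_i\in K[y]$. Since $U(1)=0$, we have $0\ne P(1)=(1-y_i)S_i(1)$, so $y_i\ne1$. At a finite place, Gauss's lemma and the integrality of $c_i$ give

$$|P(1)|\le d(y_i)\,\|P-c_iU\|\le d(y_i)\max(\|P\|,\|U\|).$$

At infinite places $|P(1)|\le\|P\|$. By the product formula for $P(1)$, the finite places therefore contribute at most $\mathcal H$ to $\Lambda$.

Now consider the infinite places. Suppose $y_i^2\ne1$. Since $y_i^2+y_i^{-2}$ is rational and $d(z)=d(1/z)$, the value $d(y_i^2)$ is the same at all infinite places. So (5) gives $-\log d(y_i^2)\le2\mu$ at each of them. As $d(y_i^2)=d(y_i)d(-y_i)\le2d(y_i)$, we obtain

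$$-\log d(y_i)\le2\mu+\log2.$$

This also holds if $y_i=-1$. Thus (9) is proved.

**Step 4: conclusion.**

Choose a set $I$ of 43 consecutive indices in $\{0,\dots,D\}$ containing an index at which $h(y_i)=\mu$. Since $|h(y_i)-h(y_{i+1})|\le\eta$,

$$\sum_{i\in I}h(y_i)\ge43\mu-903\eta.$$

At a given place, choose $j\in I$ with $d(y_j)$ minimal. By (6), $d(q^{i-j})\le\epsilon\, d(y_i)$ for all $i\in I\setminus\{j\}$. Together with (7), this gives

$$\prod_{i\in I}d(y_i)\ge\epsilon^{-84}\Delta_{42}\min_{i\in I}d(y_i).$$

Take $-\log$ and sum over all places. By (4),

$$\sum_{i\in I}h(y_i)\le84\log2+903\eta+\Lambda.$$

Combining the two bounds with Steps 2 and 3 and with (3), we get

$$43\mu-903\eta\le16\mu+(903+432+170)\eta.$$

Thus $27\mu\le2408\eta$, so $\mu<90\eta$. Finally $D\eta=h(y_D/y_0)\le2\mu<180\eta$. ∎

## 5. Proof of Theorem 1

By (K2), $\theta$ is an integer. Since $\theta_0^*$ is the multiplicity of $\theta$, equation (2) shows that $\theta_0^*,\dots,\theta^*_D$ are rational. Hence $\beta$, $\gamma^*$ and all the extended $\theta_i^*$ are rational, and so are the coefficients of $\varphi$.

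As $q\ne\pm1$, recurrence (1) gives

$$\theta_i^*=u+u'q^i+u''q^{-i}$$

with algebraic $u,u',u''$. If $q$ were a root of unity, then $\beta\in\{0,\pm1\}$ and $q^{12}=1$, so $\theta^*_{12}=\theta^*_0$. Thus $q$ is not a root of unity.

**The case $u'u''\ne0$ is impossible.** In this case we can write $\theta_i^*=T(z_i)$, where

$$T(z)=u+\kappa(z+z^{-1}),\qquad \kappa^2=u'u'',\qquad z_i=(u'/\kappa)q^i.$$

Put $T_\pm(z)=T(q^{\pm1}z)$ and define

$$P_0=(T_--T)\big((\theta-k)T+k(T-T_+)\big)-\varphi(T),\qquad U_0=(T_--T)(T_--T_+).$$

These are Laurent polynomials with exponents between $-2$ and $2$. The substitution $z\mapsto1/z$ fixes $T$ and interchanges $T_+$ and $T_-$. Hence (2), Lemma 4 and $k=a_i+b_i+c_i$ give

$$P_0(z_i)=c_iU_0(z_i),\qquad P_0(1/z_i)=b_iU_0(1/z_i)\qquad(0\le i\le D). \tag{10}$$

Here $U_0(z_i)=\delta_i(\delta_i+\delta_{i+1})$ and $U_0(1/z_i)=\delta_{i+1}(\delta_i+\delta_{i+1})$. Both are nonzero for $1\le i\le D-1$. Also,

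$$T_--T=\kappa(1-q)(z/q-1/z),\qquad T_--T_+=\kappa(q^{-1}-q)(z-1/z). \tag{11}$$

So $U_0$ has the four distinct zeros $\pm1,\pm\sqrt q$.

Suppose $P_0$ vanishes at all four. Then $P_0$ is a constant multiple of $U_0$, and (10) gives $b_1=c_2=c_1=1$. Since $c_2=1$, the neighbourhood of a vertex is a disjoint union of cliques of size $a_1+1=k-1$. Thus $k-1$ divides $k$, contrary to $k\ge3$.

So $U_0$ has a zero $\xi$ with $P_0(\xi)\ne0$. Substitute $z=\xi y$ and put $y_i=z_i/\xi$. Multiplying $P_0$ and $U_0$ by a common constant multiple of $y^2$ gives a polynomial $P$ of degree at most 4 and

$$U=(y^2-1)(q^{\pm1}y^2-1).$$

They satisfy $P(1)\ne0$, $U(y_1)\ne0$ and $P(y_i)=c_iU(y_i)$.

It remains to check that $y_i^2+y_i^{-2}$ is rational. Let $r_i=\delta_i$ if $\xi^2=q$, and $r_i=\delta_i+\delta_{i+1}$ if $\xi^2=1$. By (11), $r_i=\kappa'(y_i-y_i^{-1})$ for a constant $\kappa'\ne0$. The $r_i$ are rational, and $r_1^2-r_0r_2=\kappa'^2(\beta^2-4)$. So $\kappa'^2$ is rational, and therefore so is $y_i^2+y_i^{-2}$.

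Lemma 3 and Proposition 5 now give $D<180$, a contradiction.

**The case $u'u''=0$.** Replacing $q$ by $q^{-1}$ if necessary, we have $\theta_i^*=u+u''q^{-i}$ with $u''\ne0$. Then $\delta_i=u''(q-1)q^{-i}$. Put $[i]=(q^i-1)/(q-1)$.

By Lemma 4, $b_i+c_i=k-a_i$ is a polynomial of degree at most 2 in $[i]$. By (2), $qc_i-b_i$ is a polynomial of degree at most 1 in $[i]$. So $b_i$ and $c_i$ are polynomials of degree at most 2 in $[i]$, whose quadratic coefficients are $\alpha$ and $\alpha/q$ for some $\alpha$. The conditions $c_0=0$, $c_1=1$ and $b_D=0$ give

$$c_i=[i](1+\alpha[i-1]),\qquad b_i=([D]-[i])(\sigma-\alpha[i])$$

for some $\sigma$. Thus $\Gamma$ has classical parameters $(D,q,\alpha,\sigma)$, and so $q$ is an integer. ∎

## 6. Proof of Theorem 2

Assume $b\ge2$ and $\alpha\notin\{0,\,b-1,\,b^2/(b+1),\,b\}$. We apply an argument in the style of Runge's method to the integers $m_1$ and $m_2$.

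### Conventions

The letter $C$ denotes an absolute constant, which is increased finitely many times. We take $D$ sufficiently large in terms of its final value.

Call a rational number *tame* if its denominator is at most $b^C$. Call it *small* if, in addition, its absolute value is at most $b^C$. Both properties are preserved by a bounded number of sums and products, and the reciprocal of a nonzero small number is small. Write $w\mid^*w'$ if $w'/w$ is tame.

### Step 1: coordinates

Put $\ell=\alpha(b+1)=c_2-b-1$, a nonzero integer. Since $c_3=[3](1+\ell)>0$, we have $\ell\ge1$. Modulo $c_2$,

$$c_3\equiv-b[3],\qquad c_4=(b^2+1)(b+1+\ell[3])\equiv-b(b+1)^2(b^2+1).$$

By Lemma 3, $c_2$ divides $b^2(b+1)^2(b^2+1)[3]$. Hence $\ell$ and $\alpha$ are small. Define

$$X=b^D,\qquad Y=1+\frac{(b-1)\sigma}{\alpha},\qquad s=b-\frac{b(b-1)}{\alpha}.$$

Then $s$ is small and $s<b$. Our assumption on $\alpha$ says that $s\notin\{0,1/b,1\}$.

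Since $a_1=\sigma-1+\alpha([D]-1)$ is an integer, $Y$ is tame. From $b_{D-1}>0$ and (K5) we get

$$X/b<Y\le b^CX.$$

Consequently, for $Z\in\{X,Y\}$ and small $t$, we have $b^{-C}X\le Z-t\le b^CX$. We use two facts repeatedly.

**(a)** If $w$ is small and $Z-t\mid^*w$, then $w=0$. Indeed, a nonzero tame number has absolute value at least $b^{-C}$.

**(b)** Let $\Phi$ be a polynomial of bounded degree with small coefficients. If $X-t\mid^*\Phi(X,Y)$, then $X-t\mid^*\Phi(t,Y)$, because the difference quotient is tame. The same holds with $X$ and $Y$ interchanged.

### Step 2: the multiplicities

With $\kappa=\alpha/(b-1)$ we have

$$\sigma-\alpha[j]=\kappa(Y-b^j),\qquad \sigma-\alpha[j]+b^j=\kappa(Y-b^{j-1}s),$$

$$1+\alpha[j]=\kappa(b^j-s/b),\qquad \omega_j=\kappa(b^jY-s/b).$$

Put $g(y)=(y-1)(y-b)$ and $G(y)=g(y)(y-b^{-1})(y-b^2)$. Then (K4) becomes

$$m_1=\frac{(X-1)(Y-1)(XY-bs)}{(b-1)(X-s)(Y-s)},$$

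$$m_2=\frac{g(X)g(Y)(XY-s)(XY-b^3s)}{b(b-1)^2(b+1)(X-s)(Y-s)(X-bs)(Y-bs)}.$$

Substituting $s$ for $X$ in the first numerator gives $s(s-1)g(Y)$. Substituting $bs$ for $X$ in the second gives $b^2s^2g(bs)G(Y)$. The factors $s(s-1)$ and $b^2s^2g(bs)$ are small and nonzero. By (b) and symmetry,

$$X-s\mid^*g(Y),\quad Y-s\mid^*g(X),\quad X-bs\mid^*G(Y),\quad Y-bs\mid^*G(X). \tag{12}$$

The polynomial

$$(x-1)(y-1)(xy-bs)-s(s-1)\big(g(x)+g(y)-g(s)\big)$$

vanishes on $x=s$ and on $y=s$. It is therefore $(x-s)(y-s)$ times a polynomial with small coefficients. Since $m_1$ is an integer, the number

$$n=\frac{g(X)+g(Y)-g(s)}{(X-s)(Y-s)}$$

is tame. By the bounds on $Y/X$, it is small. Thus $(X,Y)$ is a zero of

$$\Psi(x,y)=g(x)+g(y)-g(s)-n(x-s)(y-s),$$

which has small coefficients.

### Step 3: $Y=\lambda X+\lambda_0$ with $\lambda$ and $\lambda_0$ small

The polynomial $\psi(y)=\Psi(bs,y)$ is monic and quadratic, and $X-bs\mid^*\psi(Y)$ by (b). Let $r_1y+r_0$ be the remainder of $G$ modulo $\psi$. Its coefficients are small, and by (12)

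$$r_1Y+r_0=\nu(X-bs)$$

with $\nu$ tame. The bounds on $Y/X$ show that $\nu$ is small. If $r_1\ne0$, we are done.

If $r_1=0$, then $r_0=0$ by (a). So $\psi(y)=(y-e)(y-e')$ for distinct $e,e'\in\{b^{-1},1,b,b^2\}$. Since $\psi(s)=g(bs)$,

$$(s-e)(s-e')=b^2(s-b^{-1})(s-1).$$

As $s\ne1,b^{-1}$, the six possibilities give the following.

| $\{e,e'\}$ | Consequence |
|---|---|
| $\{b^{-1},1\}$ | $b^2=1$ |
| $\{b^{-1},b^2\}$ or $\{1,b\}$ | $s=0$ |
| $\{b^{-1},b\}$ | $s=b/(b+1)$, so $\ell=(b-1)(b+1)^2/b$ |
| $\{1,b^2\}$ | $s=-b/(b+1)$, so $\ell=(b-1)(b+1)^2/(b+2)$ |
| $\{b,b^2\}$ | $s^2=b$ |

The first two rows contradict our assumptions. In the next two rows $\ell$ is not an integer, since $(b-1)(b+1)^2$ is congruent to $-1$ modulo $b$ and to $-3$ modulo $b+2$.

In the last row, comparing coefficients of $y$ in $\psi$ gives $ns=b+1$. Then $\Psi(x,y)=(y-sx)(y-x/s)$, so $Y=s^{\pm1}X$. This completes Step 3.

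### Step 4: determining the line

Since $Y>X/b$ and $\lambda_0$ is small, we have $\lambda>0$. Substitute the linear relation into (12), and apply (b) and (a). We find that the line $y=\lambda x+\lambda_0$ contains points

$$(s,p),\quad(p',s),\quad(bs,r),\quad(r',bs)$$

with $p,p'\in\{1,b\}$ and $r,r'\in\{b^{-1},1,b,b^2\}$.

If $p=p'$, the slope is $-1$, which is impossible. Interchanging $X$ and $Y$ if necessary, we may therefore assume $p=b$ and $p'=1$. Then

$$\lambda=\frac{b-s}{s-1}>0,$$

so $s>1$. Hence $bs>s$, which forces $r>p=b$, that is, $r=b^2$. The points $(s,b)$ and $(bs,b^2)$ give $\lambda=b/s$ and $\lambda_0=0$. Equating the two expressions for $\lambda$ gives $s^2=b$.

As $s$ is rational, $t=s$ is an integer, and $t\geq2$. Undoing the possible interchange, we have $Y=t^{\pm1}X=t^{2D\pm1}$. Therefore

$$\alpha=\frac{b(b-1)}{b-s}=t^2+t,\qquad \sigma=\frac{\alpha(Y-1)}{b-1}=t\,\frac{t^{2D\pm1}-1}{t-1}.\qquad∎$$
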